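\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\WW}{\mathbb W}
\newcommand{\Af}{\mathbb A_{\mathbf f}}
\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CB}{\mathcal B}
\newcommand{\CK}{\mathcal K}
\newcommand{\CR}{\mathcal R}
\newcommand{\BV}{\mathbf V}
\newcommand{\BM}{\mathbf M}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\ga}{\mathfrak a}
\newcommand{\lie}{\mathfrak g}
\newcommand{\gX}{\mathfrak X}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\DeclareMathOperator{\GL}{GL}
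\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\HT}{HT}

\begin{document}

\title[Adjoint motives at all primes]{The Tamagawa number conjecture for adjoint motives of modular forms at all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of weight $k\ge2$ with coefficients in a number field $K$, and let $A_f$ be its adjoint motive. We prove the $\lambda$-part of the Tamagawa number conjecture of Bloch and Kato for $L(A_f,0)$ and $L(A_f,1)$ at every prime $\lambda$ of $K$. The prime may divide $2$, $k!$ or the level, and no condition is placed on the residual representation. We interpolate the conjectural generators of the determinant of Galois cohomology by a volume form on the spectrum of the big Hecke algebra, and show that this form has neither zeros nor poles.
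\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The subject of this paper is the exact value of the adjoint $L$-function of a newform at $s=0$ and $s=1$. Bloch and Kato \cite{BK} predict this value one prime at a time. Diamond, Flach and Guo \cite{DFG} confirmed the prediction outside an explicit finite set of primes, which always contains those above $2$. We show that it holds at the remaining primes as well, so that the conjecture is true in full for these motives.

\subsection{Some history}

Hida \cite{Hi} discovered that the adjoint $L$-value measures congruences between modular forms. The work of Wiles \cite{Wi} and Taylor--Wiles \cite{TW} equates such congruence numbers with orders of Selmer groups. Combining the two with integral $p$-adic Hodge theory, Diamond, Flach and Guo proved the $\lambda$-part of the conjecture for a newform of weight $k$ and level $N$ under two conditions on the prime $\lambda\mid p$:
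\begin{itemize}
\item $\lambda$ does not divide $Nk!$;
\item the residual representation is absolutely irreducible over the quadratic subfield of $\QQ(\mu_p)$.
\end{itemize}
The first condition makes Fontaine--Laffaille theory available, and the second is needed for the Taylor--Wiles method.

Much is now known about the Selmer group without these conditions. Its finiteness follows from work of Kato \cite{Ka} and Newton--Thorne \cite{NT}. Khare and Patrikis \cite{KP} bound its order explicitly under a Taylor--Wiles hypothesis. As for the exact formula, Diamond, Iyengar, Khare and Manning have announced cases in which $p\le k$ or $p\mid N$. Their approach uses integral $R=\TT$ theorems and the $p$-adic local Langlands correspondence; see the introductions of \cite{IKM} and \cite{KP}.

\subsection{The framework}\label{ss:frame}

Let $M_f$ be the motive of $f$, with its realizations and comparison isomorphisms at all primes. Put $A_f=\ad^0M_f$ and $B_f=A_f(1)$, and let $M$ be one of these two. Then $M$ is critical and $L(M,0)\ne0$. Deligne's period $c^+(M)$ lies in $\RR\otimes\Delta_{\mathbf f}(M)$, where
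$$\Delta_{\mathbf f}(M)=\Hom_K(\det M_B^+,\det t_M),\qquad t_M=M_{\mathrm{dR}}/\Fil^0,$$
and $b(M)=c^+(M)/L(M,0)$ is a basis of $\Delta_{\mathbf f}(M)$ \cite{DFG}.

Let $S$ be a finite set of primes containing $p$ and the primes of bad reduction. Since the Selmer groups vanish (Proposition~\ref{prop:van}), there is a canonical isomorphism
$$K_\lambda\otimes_K\Delta_{\mathbf f}(M)\cong\det R\Gamma_c(\ZZ[1/S],M_\lambda).$$
Here $R\Gamma_c$ is the fibre of restriction to the places in $S\cup\{\infty\}$, with ordinary cohomology at $\infty$. The \emph{$\lambda$-part of the Bloch--Kato conjecture} asserts that $b(M)$ is a basis of the lattice $\det R\Gamma_c(\ZZ[1/S],\mathcal M_\lambda)$, where $\mathcal M_\lambda\subset M_\lambda$ is a stable lattice. This statement does not depend on $S$ or $\mathcal M_\lambda$, and is unaffected by enlarging $K$ \cite{FPR,BF}.

For $M=B_f$ the isomorphism is simple to describe. We have $H^1_c=B_{f,\lambda}^+$, and the Bloch--Kato exponential identifies $H^2_c$ with $K_\lambda\otimes t_{B_f}$. In these terms the image of $b(B_f)$ is
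$$b^S=c^+(B_f)/L^S(A_f,1),$$
where $L^S$ is the $L$-function without its Euler factors at $S$.

\subsection{The main theorem}

\begin{theorem}[=Theorems \ref{thm:B} and \ref{thm:A}]\label{thm:main}
Let $f$ be a newform of weight $k\ge2$, of any level and character, with coefficients in $K$. For every finite prime $\lambda$ of $K$, the $\lambda$-part of the Bloch--Kato conjecture holds for $A_f$ and $A_f(1)$.
\end{theorem}

In particular the full conjecture, including the power of $2$, holds at $s=1$ and $s=2$ for the symmetric square of every elliptic curve over $\QQ$.

We do not compute Selmer groups or Tamagawa numbers separately. Following the point of view of Kato \cite{Ka93}, we let $f$ vary in the spectrum of the big Hecke algebra $\TT$ with fixed determinant, a ring of dimension three. There are four steps.
\begin{itemize}
\item The unbounded denominators theorem of Calegari, Dimitrov and Tang \cite{CDT} yields a $q$-expansion principle for completed cohomology. Together with Poincar\'e duality, this produces a generator of the dualizing module of $\TT$ in codimension one (\S\ref{sec:cc}).
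\item A reciprocity law evaluates this volume form at each newform (\S\ref{sec:rec}). The value is essentially $b^S$.
\item We compare the volume form with the determinant of Galois cohomology at primes of height one. It follows that the truth of the conjecture depends only on the residual representation (\S\ref{sec:det}).
\item At minimal level the comparison is an equality. This is proved by patching at one-dimensional primes, where the Galois image is large whatever the residual representation may be (\S\ref{sec:tw}).
\end{itemize}
In \S\ref{sec:bk} we deduce the theorem for $B_f$, and pass to $A_f$ by the functional equation.

Several ideas are borrowed. The $q$-expansion of a class in completed cohomology, and its relation with Colmez's functor, come from the Kirillov model of Colmez and Wang \cite{CW}. The geometric reading of bounded denominators is familiar from the study of noncongruence curves \cite{Chen}. We use Kohlhaase's smooth duality \cite{Ko} and Dospinescu's description of the infinitesimal action on $(\varphi,\Gamma)$-modules \cite{Do}. Patching at one-dimensional primes is due to Skinner--Wiles \cite{SW} and, for completed cohomology, to Pan \cite{Pa}. Our choice of auxiliary primes follows Khare--Wintenberger \cite{KW}. The last step is in the tradition of Benois--Berger \cite{BB}. It rests on theorems of Nakamura \cite{Na} and Ishida--Nakamura \cite{IN}; the latter is needed only for $A_f$, and only when $f$ is supercuspidal at $p$.

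\section{Generalities}

We fix a prime $p$ and a finite extension $E$ of $\QQ_p$, which we enlarge when convenient. It has ring of integers $\CO$, uniformizer $\varpi$ and residue field $\FF$. We write $a\sim b$ if $a\in\CO^\times b$. Linear duals are denoted by ${}^*$ and duals with values in $E/\CO$ by ${}^\vee$. The cyclotomic character is $\chi$, complex conjugation is $c$, and $G_S$ is the Galois group of the maximal extension of $\QQ$ unramified outside $S\cup\{\infty\}$. Decomposition and inertia groups are $G_\ell$ and $I_\ell$.

\subsection{Galois representations}

A representation $V$ of $G_S$ over $E$ is \emph{cuspidal} if it is a Tate twist of the representation attached to a newform of weight at least $2$.

\begin{prop}\label{prop:van}
Let $V$ be cuspidal, $A=\ad^0V$ and $B=A(1)$. Then $H^0(G_\ell,B)=0$ for all $\ell$, and
$$H^1_{\mathbf f}(\QQ,A)=H^1_{\mathbf f}(\QQ,B)=H^2(G_S,A)=0.$$
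The map $\exp^*:H^1(G_S,A)\to\Fil^0D_{\mathrm{dR}}(A)$ is an isomorphism of planes.
\end{prop}

\begin{proof}
The first claim follows from local-global compatibility, since the local components of a cusp form are generic. If $V$ is not of CM type, $H^1_{\mathbf f}(\QQ,A)=0$ by \cite[Theorem B]{NT}. Otherwise $A$ is the sum of an odd quadratic character and $M_g(k-1)$, where $g$ has weight $2k-1$. The Selmer group of the first summand vanishes because class groups are finite. That of the second vanishes by \cite[Theorem 14.2]{Ka}, as $k-1$ is critical and not central. The other claims follow by Poitou--Tate duality.
\end{proof}

Fix an odd semisimple $\bar\rho:G_S\to\GL_2(\FF)$ and an odd de Rham character $\psi$ lifting $\det\bar\rho$. Let $R$ be the universal pseudodeformation ring of $\bar\rho$ with determinant $\psi$, with maximal ideal $\gm$. Let $\gX\to\Spec R$ be the scheme of framed representations. We recall the following from \cite{Ch,WE} and \cite[\S3]{BIP}.

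The ring $R$ is noetherian. The Cayley--Hamilton quotient of $R[[G_S]]$ is finite over $R$, and is an Azumaya algebra over the absolutely irreducible locus. The scheme $\gX$ is affine of finite type over $R$, and is a $\PGL_2$-torsor over that locus. Every nonempty closed $\PGL_2$-stable subset of $\gX$ contains $\bar\rho$. The completed local rings of $\gX$ at closed points above $\gm$ are the usual framed deformation rings. The same statements hold for any topologically finitely generated profinite group in place of $G_S$.

A prime of $R$ outside the absolutely irreducible locus is called \emph{Eisenstein}. By class field theory the Eisenstein locus has dimension at most $2$, and its special fibre has dimension at most $1$. By Proposition~\ref{prop:van}, $R[1/p]$ is regular of dimension $2$ at a cuspidal point, with tangent space $H^1(G_S,A)$. Modules of differentials are always understood to be continuous.

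\subsection{Representations of $\GL_2(\QQ_p)$}

Put $G=\GL_2(\QQ_p)$, $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $d(a)=\left(\begin{smallmatrix}a&0\\0&1\end{smallmatrix}\right)$. The letter $U$ denotes a principal congruence subgroup $U(n)\subset\SL_2(\ZZ_p)$ of level $p^n$ with $n\ge2$. Let $h,u^+,u^-$ be the standard basis of $\lie=\mathfrak{sl}_2$.

Let $C=\mathbb C_p$, and let $\Ainf$, $\theta$, $[\epsilon]$ and $t$ have their usual meanings; put $T=[\epsilon]-1$. For a representation $V$ of $G_p$ set
$$\tilde D(V)=(W(C^\flat)\otimes V)^{\ker\chi},\qquad \tilde D^+(V)=(\Ainf\otimes V)^{\ker\chi}.$$
The mirabolic group acts on these: $n(b)$ as $[\epsilon^b]$, $d(p)$ as $\varphi$, and $d(\chi(g))$ as $g\in G_p$.

We consider two kinds of representations $\pi$ of $G$, always with a central character. They are the smooth $\CO[G]$-modules of finite length, and the admissible unitary Banach representations whose reduction has finite length. In both cases $\pi^\vee$ denotes the dual. A module is \emph{small} if it is finite, respectively finite-dimensional. We use the following results of Colmez, which hold for every $p$ (\cite[Ch.\ II, IV, V]{Co}, \cite{CD}).

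\begin{enumerate}
\item[(C1)] There is an exact functor $\BV$ to representations of $G_p$. It kills exactly the small representations, and $\SL_2(\QQ_p)$ acts trivially on these.
\item[(C2)] The $(\varphi,\Gamma)$-module $D$ of $\BV(\pi)^\vee(1)$ is the module of sections over $\ZZ_p$ of a $G$-equivariant sheaf on $\PP^1(\QQ_p)$, with global sections $D\boxtimes\PP^1$. There is a natural $G$-map $\beta:\pi^\vee\to D\boxtimes\PP^1$ with small kernel. The values of $\Res_{\ZZ_p}\circ\beta$ lie in $D^\sharp$, which is overconvergent, and compact in the integral case. The cokernel $\check\pi$ of $\beta$ is a representation of the same kind as $\pi$. We have $\BV(\check\pi)=\BV(\pi)^\vee(1)$, and $\check{\check\pi}$ agrees with $\pi$ up to small representations.
\item[(C3)] There is a natural mirabolic-equivariant map $j:\tilde D(\BV(\pi))\to\pi$. Its cokernel is small and its kernel agrees with $\tilde D^+$ up to small modules; the $n(b)$ act trivially on these small modules. It is given by
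$$\langle l,j(z)\rangle=\lim_{i\to\infty}\res\Bigl(\langle d(-1)l^{(i)},z^{(i)}\rangle\frac{dT}{1+T}\Bigr).$$
Here $l^{(i)}=\Res_{\ZZ_p}d(p^i)\beta(l)$, and $\varphi^{-i}(z^{(i)})$ is the $i$-th normalized Tate trace of $z$. For $\check\pi$, the map $j$ is induced by the inclusion $\tilde D\subset D\boxtimes\PP^1$.
\item[(C4)] In the Banach case, $\beta$ extends to a $G$- and $\lie$-equivariant map from the dual of $\pi^{\mathrm{an}}$ to $D_{\mathrm{rig}}\boxtimes\PP^1$, whose values converge on a fixed annulus. The Lie algebra of $G$ acts continuously on $D_{\mathrm{rig}}$, compatibly with $\Res_{\ZZ_p}$, with $u^+$ acting as $t$ and $\mathrm{diag}(1,0)$ as $\nabla$.
\end{enumerate}

For a module $N$ with a continuous action of $U$, put $\Sm^i(N)=\varinjlim_nH^i(U(n),N)$. If $N$ is finite, this vanishes for $i>0$. We fix compatible fundamental classes of the groups $U(n)$. If $N$ is finitely generated over $\Omega=(\CO/\varpi^a)[[U]]$, Poincar\'e duality gives $H^3(U,N)=N_U$ and
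\begin{equation}\label{eq:locdual}
\Sm^i(N)=\Ext^{3-i}_\Omega(N,\Omega)^\vee .
\end{equation}

\begin{lemma}\label{lem:sm}
Let $\pi$ be smooth of finite length. Then $\Sm^0(\pi^\vee)$ is finite and $\Sm^i(\pi^\vee)=0$ for $i\ge2$. The connecting map $\delta:\check\pi\to\Sm^1(\beta\pi^\vee)=\Sm^1(\pi^\vee)$ is injective with finite cokernel.
\end{lemma}

\begin{proof}
A section $z\in D\boxtimes\PP^1$ is determined by the restrictions to $\ZZ_p$ of $z$ and of its translate by the Weyl element. On $D$, the operator $n(p^n)-1=\varphi^n(T)$ is invertible. Hence $\Sm^0(D\boxtimes\PP^1)=0$, so $\Sm^0(\pi^\vee)$ is finite and $\delta$ is injective.

If $z$ represents a vector of $\check\pi^{U(n)}$, both restrictions lie in $\varphi^n(T)^{-1}D^\sharp$. So $\check\pi^{U(n)}$ has length $O(p^n)$. Applying this to $\check\pi$ in place of $\pi$, we see that $\pi^\vee$ has dimension at most $1$ over $\Omega$. By \eqref{eq:locdual}, $\Sm^i(\pi^\vee)=0$ for $i\ge2$.

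The $\Omega$-modules of dimension at most $1$, modulo finite ones, form a category of finite length on which $\Ext^2_\Omega(-,\Omega)$ is a duality. Measured in this category, $\Sm^1(\pi^\vee)$ has the same length as $\pi$. Thus the length of $\check\pi$ is at most that of $\pi$. By symmetry they are equal, so the cokernel of $\delta$ is finite.
\end{proof}

\section{Completed cohomology}\label{sec:cc}

In this section we construct the volume form.

\subsection{$\sigma$-constructions}

Let $\mathcal Y$ be the pro-curve over $\bar\QQ$ classifying elliptic curves up to isogeny with a basis $(\mathsf x,\mathsf y)$ of the rational adelic Tate module. Put $\CH=H^1(\mathcal Y,E/\CO)$, a smooth representation of $\GL_2(\Af)\times G_\QQ$.

Let $U^p\subset\GL_2(\hat\ZZ^p)$ be an open subgroup containing the scalars. Let $\sigma$ be a finitely generated $\CO$-module with a continuous action of $U^p\QQ_p^\times/\ZZ[1/p]^\times$. We assume that $\QQ_p^\times$ acts by a locally algebraic character, and that for $\ell\notin S$ the group $\GL_2(\ZZ_\ell)$ lies in $U^p$ and acts trivially. Put $Y_U=\mathcal Y/U^pU\QQ_p^\times$ and
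$$H(\sigma)=\varinjlim_UH^1(Y_U,\sigma^\vee)_{\bar\rho},\qquad M(\sigma)=H(\sigma)^\vee,\qquad\BM(\sigma)=\BV(H(\sigma))^\vee .$$
The subscript denotes localization at the maximal ideal of the Hecke algebra attached to $\bar\rho$. The representation $H(\sigma)$ of $G$ is admissible with a central character. It is therefore a union of representations of finite length \cite[Theorem 2.3.8]{Em}, and $\BV$ is defined on it by passing to the limit.

The corresponding $H^2$ vanishes, and $\SL_2(\QQ_p)$ acts trivially on $H^0$. So \emph{$\BM(\sigma)$ is an exact functor of $\sigma$}. For the same reason $\SL_2(\QQ_p)$ acts trivially on the kernel of $H(\sigma)\to\Hom(\sigma,\CH)$.

Suppose that $\sigma$ is a lattice. Then $M(\sigma)$ is a summand of the kernel of a map $C_1\to C_0$ of finite free $\CO[[U]]$-modules. Let $W$ run over the irreducible algebraic representations of $\GL_2$ with the appropriate central character. Tensoring the complex with $W^*$ computes the dual of the classical group $H^1(Y_U,\sigma^*\otimes W)$, and $\CO[[U]]$ acts faithfully on $\bigoplus W^*$. Hence \emph{a relation between Hecke operators and Galois elements holds on $H(\sigma)$ as soon as it holds on classical cohomology}.

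It follows that the completed Hecke algebra $\TT(\sigma)$, generated by the operators at primes outside $S$, is reduced and $\CO$-flat, with a dense set of classical points. It carries a pseudorepresentation, and the action of $G_S$ on $H(\sigma)$ satisfies the Cayley--Hamilton identity. The algebra $\TT(\sigma)$ acts faithfully on $\BM(\sigma)$, because $M(\sigma)$ has no nonzero $U$-invariants. If the centre of $U^p\QQ_p^\times$ acts on $\sigma$ by the character corresponding to $\psi$, we say that $\sigma$ \emph{has determinant $\psi$}. Then $\TT(\sigma)$ is a quotient of $R$, and has dimension at most $3$ by Proposition~\ref{prop:van}.

The following case will be called \emph{Whittaker level}. At each $\ell\in S-\{p\}$ take the group $U_0(\ell^m)$, and let $\sigma$ be the character of determinant $\psi$ which is trivial on $d(\hat\ZZ^{p\times})$ and depends only on the lower right entry. For large $m$ this character extends to the group $U_0(\ell^m)n(\ell^{-1}\ZZ_\ell)$, in which $U_0(\ell^m)$ has index $\ell$. So
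$$e=\prod_{\ell\in S-\{p\}}\Bigl(1-\frac1\ell\sum_{i=0}^{\ell-1}n(i/\ell)_\ell\Bigr)$$
acts on $H(\sigma)$ as an idempotent, self-adjoint for Poincar\'e duality. We write
$$H=eH(\sigma),\qquad M=eM(\sigma),\qquad\BM=e\BM(\sigma).$$
Let $\TT$ be the image of $R$ in $\End H$, and $\CE$ the image of $R[[G_S]]$.

On classical forms, $e$ deletes the Fourier coefficients whose index is divisible by a prime in $S-\{p\}$. The conductors of lifts of $\bar\rho$ are bounded away from $p$. We can and do take $m$ so large that every cuspidal point of $R$ lies in $\Spec\TT$.

\subsection{The $q$-expansion principle}

Fix compatible roots of unity of all orders in $C$. They define elements $[\epsilon^b]\in\Ainf$ for all $b\in\Af$. Put
$$\WW=W(C^\flat)\otimes E/\CO,\qquad\WW^+=\Ainf\otimes E/\CO,\qquad\WW^-=\varprojlim_r\WW/[r]^{-1}\WW^+,$$
where $r\in C^\flat$, $0<|r|<1$ and $|r|\to1$.

A class $v\in\CH$ comes from a compactified modular curve $X(N)$, since raising the level kills ramification at the cusps. Consider the Tate curve, with $\mathsf x$ given by the roots of unity and $\mathsf y$ by the roots of $q$. It maps the disc $\mathcal D_r=\{|q|\le|r|\}$, with coordinate $q^{1/N}$, to $X(N)$. Let $\tilde{\mathcal D}_r$ be the perfectoid disc obtained by extracting $p$-power roots of the coordinate. By Artin--Schreier--Witt theory on the tilt, the restriction of $v$ to $\tilde{\mathcal D}_r$ is represented, modulo the image of $\varphi-1$, by a series
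$$y=\sum_{a\ge0}y_a[q]^a,\qquad y_a\in\WW,\quad y_a[r]^a\to0 .$$
For $a\in\QQ_{>0}$ put
$$P_a(v)=\sum_{i\in\ZZ}\varphi^{-i}(y_{p^ia}).$$
Modulo $[r]^{-a}\WW^+$ the sum is finite and independent of the choice of $y$. So it defines an element of $\WW^-$. We write $P=P_1$. From the action of isogenies and of $G_p$ on the Tate curve we get
\begin{equation}\label{eq:equiv}
\begin{aligned}
P(d(a)v)&=P_a(v)\quad(a\in\QQ_{>0}),& P(d(p)v)&=\varphi P(v),\\
P(n(b)v)&=[\epsilon^b]P(v)\quad(b\in\Af),& P(g\,d(\hat\chi(g))v)&=gP(v)\quad(g\in G_p).
\end{aligned}
\end{equation}
Here rational matrices act at all finite places, and $\hat\chi$ is the cyclotomic character with values in $\hat\ZZ^\times$.

\begin{theorem}\label{thm:qexp}
Let $v\in\CH$. If $P(g\,d(a)v)=0$ for all $g\in G_\QQ$ and $a\in\Af^\times$, then $v=0$.
\end{theorem}

\begin{proof}
Suppose first that $P_a(v)=0$ for all $a>0$. Only finitely many $y_a$ lie outside $[r]^{-a}\WW^+$. Modulo $\varphi-1$ we can remove $y_0$, and collect the exceptional terms of each $p^\ZZ$-orbit at a single exponent. Then every $y_a$ lies in $[r]^{-a}\WW^+$. So $y$ is topologically nilpotent on any smaller disc, and there it lies in the image of $\varphi-1$. The tower $\tilde{\mathcal D}_r\to\mathcal D_r$ is totally ramified at the origin, and $r$ is arbitrary. Hence $v$ vanishes on every $\mathcal D_r$.

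Now let $Z$ be the \'etale abelian cover, of $p$-power degree, defined by $v$ over one component of $X(N)$. The hypothesis shows that $Z$ splits over the open disc $|q|<1$ for every embedding $\bar\QQ\to\mathbb C_p$. It also splits for every embedding $\bar\QQ\to\mathbb C_\ell$ with $\ell\ne p$, because units on a closed $\ell$-adic disc have $p$-power roots.

Let $g$ be a function on a component of $Z$ which is integral over the ring generated by the $j$-invariant. At every finite place, $g$ is analytic on the punctured open disc, and $|g|\le|q|^{-a}$ for a fixed $a$. So the $q$-expansion of $g$ has algebraic integer coefficients.

By \cite[Theorem 1.0.1]{CDT}, a modular form for a finite index subgroup of $\SL_2(\ZZ)$ with expansion in $\ZZ[[q^{1/N}]]$ is modular for a congruence subgroup. This extends to algebraic integer coefficients, by taking traces of scalar multiples. Applying it to the product of $g$ with a power of the discriminant, we find that $g$ is a congruence function. Such $g$ generate the function field. So $Z$ is dominated by a congruence cover, and $v=0$.
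\end{proof}

\subsection{Finiteness}

Note that $\BM(\sigma)$ has two commuting Galois actions: the \emph{global} action of $G_S$, and the \emph{local} action of $G_p$ given by $\BV$.

\begin{prop}\label{prop:fin}
\begin{enumerate}
\item If $\sigma$ is a lattice of determinant $\psi$, then $\BM(\sigma)$ is finitely generated over $\TT(\sigma)$. If $\sigma_Q$ is the restriction of $\sigma$ to Iwahori level at a set $Q$ of further primes, the number of generators of $\BM(\sigma_Q)$ is bounded in terms of $\sigma$ and $\#Q$.
\item At Whittaker level, $P$ defines an element $P\in\BM$ which generates $\BM$ over $\CE$. It is fixed by the diagonal action of $G_p$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\pi\subset H(\sigma)$ have finite length, and put $\tilde D=\tilde D(\BV(\pi))$. For $\varsigma\in\sigma$, $g\in G_\QQ$ and a finite idele $a$ trivial at $p$, consider the map
$$z\mapsto P\bigl(g\,d(a)\,j(z)(\varsigma)\bigr)$$
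from $\tilde D$ to $\WW^-$. It kills an open submodule and commutes with the $[\epsilon^b]$ for $b\in\QQ_p$. Since $T$ is invertible on $\tilde D$, it lifts uniquely to a linear map $\tilde D\to\WW$. To find the lift at $z$, lift the value at $T^{-i}z$, multiply by $T^i$, and let $i\to\infty$. We obtain elements
$$P_{a,g,\varsigma}\in W(C^\flat)\otimes\BV(\pi)^\vee .$$
By \eqref{eq:equiv} they are permuted by $\varphi$ and by $G_p$. Their span is therefore $W(C^\flat)\otimes V_0^\perp$ for a subrepresentation $V_0\subset\BV(\pi)$. The group $j(\tilde D(V_0))$ is stable under $d(\QQ_p^\times)$, so it maps to zero in $\Hom(\sigma,\CH)$ by Theorem~\ref{thm:qexp}. It is then killed by $T$. It is also $T$-divisible, so it is zero, and $V_0=0$ by (C3). Thus the $P_{a,g,\varsigma}$ span.

Take $\pi\subset H(\sigma)[\gm]$. We bound the number of triples $(a,g,\varsigma)$ needed. Finitely many $\varsigma$ suffice, and finitely many $g$ suffice because the Cayley--Hamilton algebra is finite. The number of $g$ is bounded in terms of $\#Q$, since the Galois groups involved have boundedly many generators.

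Suppose the level at $\ell\ne p$ divides $\ell^i$. Then $P_{a,g,\varsigma}$ depends on $a_\ell$ only modulo an open subgroup of $\ZZ_\ell^\times$. By \eqref{eq:equiv} it vanishes unless $a_\ell\in\ell^{-i}\ZZ_\ell$. In that range the operator $\mathbf U_\ell=\sum_bn(\ell^ib)d(\ell)$, with $b$ running modulo $\ell$, replaces $a_\ell$ by $\ell a_\ell$, up to a unit. On classical forms of this level, $\mathbf U_\ell$ is killed by a fixed power of itself times the characteristic polynomial of a Frobenius element, suitably normalized. The same relation therefore holds on $H(\sigma)$, and finitely many $a_\ell$ suffice. At $\ell\in Q$ the relation is quadratic and $a_\ell\in\{1,\ell\}$ suffice. At unramified primes the Hecke operators reduce us to $a_\ell=1$. This bounds $\dim\BM(\sigma)/\gm$ and proves (1).

At Whittaker level, the idempotent $e$ ensures that only $a=1$ is needed. Moreover $d(\hat\ZZ^{p\times})$ acts trivially. So $P=P_{1,1,1}$ is fixed by $\varphi$ and lies in $\BV(\pi)^\vee$. Its diagonal invariance is the last formula of \eqref{eq:equiv}.
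\end{proof}

\subsection{Pairings}

In this subsection $H$, $M$, $\BM$ and $\TT$ refer either to a lattice $\sigma$ of determinant $\psi$, or to Whittaker level. Let $H'$ and $H'_c$ be the analogues of $H$ for $\sigma^*$, without and with compact supports, with Hecke operators acting by their adjoints.

Elements $x,y\in\gm$ are \emph{parameters} if $\TT$ is finite over $\Lambda=\CO[[x,y]]$. They exist because $\dim\TT\le3$. We write them as limits of polynomials in Hecke operators, so that they act on all the groups below. They are \emph{adapted} to a cuspidal point $f$ if they vanish at $f$ and $dx,dy$ span the cotangent space there. To find adapted parameters, choose parameters in the prime ideal $\gp_f$ and add suitable elements of $\varpi\gp_f$.

\begin{theorem}\label{thm:dual}
Let $x,y$ be parameters. Then $x,y$ is a regular sequence on $M$, and $\BM$ is free over $\Lambda$. There is an isomorphism
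$$\BV(H'_c)^\vee\cong\Hom_\Lambda(\BM,\Lambda),$$
compatible with the global and local Galois actions up to opposite Tate twists.
\end{theorem}

\begin{proof}
Let $M_i$ be the analogue of $M$ for $\sigma/\varpi^i$. The complex $\varprojlim_UR\Gamma_c(Y_U,\sigma/\varpi^i)(1)$ is perfect over $(\CO/\varpi^i)[[U]]$. By Poincar\'e duality, the relevant summand of its $H^1$ is $M_i$, and its $H^2$ is finite. Its continuous $U$-cohomology is $R\Gamma_c(Y_U,\sigma/\varpi^i)(1)[-3]$. Passing to the limit over $U$, we find that $\Sm^0(M_i)=\Sm^1(M_i)=0$ and that $\Sm^2(M_i)$ is finite. Moreover the maps
\begin{equation}\label{eq:top}
H^3(U,M_i)=(M_i)_U\to H^1_c(Y_U,\sigma/\varpi^i)(1)
\end{equation}
induce a $G$-isomorphism $\Sm^3(M_i)\cong H'_c[\varpi^i](1)$.

Consider the Koszul complex of $x^a,y^b$ on $M_i$, placed in degrees $-2,-1,0$. Its homology groups are dual to admissible representations on which $\BV$ is finite, by Proposition~\ref{prop:fin}. These representations thus have finite length, and Lemma~\ref{lem:sm} applies to them. By the previous paragraph, the groups $\Sm^*$ of the complex vanish in negative degrees and are finite in degree $0$. So each higher homology group has $\Sm^0=0$ and $\Sm^1$ finite. By the lemma it is finite, and hence zero. Thus $x^a,y^b$ is regular on each $M_i$, so on $M$ and on $\BM$, and also on $\BM/\varpi$. As $\BM$ is $\CO$-flat, it is free over $\Lambda$.

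Let $I=(\varpi^i,x^a,y^b)$, and let $\pi_I$ be the dual of $M_i/(x^a,y^b)$. The connecting maps give
\begin{equation}\label{eq:kappa}
\kappa:\check\pi_I\xrightarrow{\delta}\Sm^1(M_i/(x^a,y^b))\to\Sm^2(M_i/x^a)\to\Sm^3(M_i).
\end{equation}
This is a map to $H'_c[I](1)$ with finite kernel and cokernel. Applying $\BV$ and (C2) gives $\BM/I\cong\BV(H'_c[I])$. Now take the direct limit over $I$ and dualize.
\end{proof}

\subsection{The volume form}

From now on $H$, $M$, $\BM$ and $\TT$ refer to Whittaker level, and we assume that they are nonzero. By Theorem~\ref{thm:dual}, $\TT$ is equidimensional of dimension $3$, so its cuspidal points are dense. Write $\Frac\TT$ for its total ring of fractions, $\Tr$ for the trace to $\Frac\Lambda$, and
$$\mathfrak C=\{z\in\Frac\TT:\Tr(z\TT)\subset\Lambda\}=\Hom_\Lambda(\TT,\Lambda).$$

The representation $H'$ is again of Whittaker level. So Proposition~\ref{prop:fin} gives a generator $P'$ of $\BV(H')^\vee$. Through $H'_c\to H'$ and Theorem~\ref{thm:dual} it defines a $\Lambda$-linear form on $\BM$. Define
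$$\Phi:\CE\to\Lambda,\qquad\Phi(g)=P'(P\circ g).$$

\begin{prop}\label{prop:w}
\begin{enumerate}
\item The map $g\mapsto P\circ g$ is an isomorphism $\CE\cong\BM$. There is $w\in\Frac\TT$ such that $\Phi(g)=\Tr(w\tr g)$.
\item $\Spec\TT$ is connected in codimension one.
\item Let $\gq$ be an Eisenstein prime of $\TT$ of height one. At a general closed point of $V(\gq)[1/p]$, the completions of $R$ and $\TT$ agree. They are the universal deformation ring of a non-split extension of two distinct characters, and this ring is formally smooth.
\item For every prime $\gq$ of height one, $w$ generates $\mathfrak C_\gq$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) A cuspidal point which is reducible on $G_p$ is a twist of an ordinary form. By Hida theory, such points lie in a closed subset of dimension $2$. Hence $G_p$ spans the Azumaya algebra $\CE\otimes\Frac\TT$. As $P$ is diagonally invariant, its annihilator in $\CE$ is stable under multiplication by $G_p$ on both sides. So it is generically a two-sided ideal. It is therefore zero, since $\BM$ is faithful and torsion-free.

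We can write $\Phi(g)=\Tr(\tr(wg))$ with $w\in\CE\otimes\Frac\TT$. The diagonal invariance of $P$ and $P'$ shows that $w$ commutes with $G_p$. So $w$ is central.

(2) Otherwise there is a nontrivial idempotent $\varepsilon\in\Frac\TT$ which lies in the localization of $\TT$ at every height one prime of $\Lambda$. Since $\CE$ is free over $\Lambda$, we get $\varepsilon\in\CE$. Then $\varepsilon=\det\varepsilon$ lies in the local ring $\TT$, a contradiction.

(3) For dimension reasons, $V(\gq)$ is the image of a component of the space of pairs of characters $(\chi_1,\chi_2)$ with product $\psi$. Iwasawa proved the weak Leopoldt conjecture for cyclotomic $\ZZ_p$-extensions. So at a general closed point, both odd characters $(\chi_1/\chi_2)^{\pm1}$ have $H^2=0$ and one-dimensional $H^1$.

Let $\hat R$ be the completed local ring at such a point. By \cite[\S\S1.4, 1.5]{BC}, the Cayley--Hamilton algebra over $\hat R$ is a generalized matrix algebra whose off-diagonal entries are cyclic modules. So the reducibility ideal has one generator $r$, and $\hat R/r$ is a quotient of the deformation ring $E[[z]]$ of $\chi_1$. The completion of $\TT$ has dimension $2$, so it equals $\hat R=E[[z,r]]$, and
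$$\CE\otimes\hat R=\begin{pmatrix}\hat R&\hat R\\ r\hat R&\hat R\end{pmatrix}.$$
The resulting representation over $\hat R$ deforms a non-split extension. The deformation ring of that extension is formally smooth of dimension $2$ and surjects onto $\hat R$. So it equals $\hat R$.

(4) The map $H'_c\to H'$ is surjective. The group $G_S$ acts on its kernel through an abelian quotient, since the cusps are defined over $\QQ^{\mathrm{ab}}$. Hence $G_S$ acts through an abelian quotient on
$$\Hom_\TT(\CE,\mathfrak C)/w\CE .$$
If $\gq$ is not Eisenstein, $\CE_\gq$ is an Azumaya algebra of rank $4$. So this module vanishes at $\gq$, and $w$ generates $\mathfrak C_\gq$.

If $\gq$ is Eisenstein, we use the description in (3). Pairing with a diagonal idempotent shows that $w\in\mathfrak C_\gq$. If $w\in r\mathfrak C_\gq$, the module above surjects onto the dual of $\CE/r$, on which the noncommutative algebra $\CE/r$ acts faithfully. This is impossible.
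\end{proof}

\section{The reciprocity law}\label{sec:rec}

In this section we evaluate $w\,dx\wedge dy$ at a cuspidal point $f$ of weight $k$, to which $x,y$ are adapted. We put $s=k-1$.

\subsection{Statement}

Cup product with the class in $H^0$ given by the Weil pairing twists $H$ by $\chi$. It respects $P$ and Poincar\'e duality, so it does not change $w$. We may thus assume that $f$ occurs in $H^1(Y_U,\sigma^*\otimes W)$ with $W=\Sym^{k-2}(E\mathsf x\oplus E\mathsf y)$. We take $U=U(n)$ with $n$ large.

The automorphic representation of $f$ contains a holomorphic form fixed by $d(\hat\ZZ^\times)$, with $q$-expansion
$$f^S=\sum_{(i,S)=1}a_iq^i,\qquad a_1=1.$$
Its contragredient contains the form $\bar f^S$ with the complex conjugate coefficients. These vectors cut out two-dimensional Galois representations
$$V\subset H^1(Y_U,\sigma^*\otimes W),\qquad V'\subset H^1_c(Y_U,\sigma\otimes W^*).$$
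They give de Rham classes $\omega_f=f^S\omega_{\mathrm{can}}^{k-2}\,dq/q$ and $\omega_{\bar f}$. In the second, $\omega_{\mathrm{can}}^{k-2}$ is the linear form $v^{k-2}\mapsto\langle v,\omega_{\mathrm{can}}\rangle^{k-2}$.

Let $(\,,)$ be the Poincar\'e pairing on $Y_U$, and put $A=\ad^0V$. The plane $\Fil^0D_{\mathrm{dR}}(A)$ has a basis $\mathsf H,\mathsf X$ with
$$\mathsf H\omega_f=\omega_f,\qquad\mathsf X=(\,\cdot\,,\omega_{\bar f})\,\omega_f .$$
Define cotangent vectors $\alpha_1,\alpha_2$ at $f$ by $\exp^*\xi=\alpha_1(\xi)\mathsf H+\alpha_2(\xi)\mathsf X$. The product $\alpha_1\wedge\alpha_2$ does not depend on the choice of $\mathsf H$.

\begin{theorem}\label{thm:rec}
At $f$ we have $w\,dx\wedge dy\sim2p^{3n-1}(k-1)!\;\alpha_1\wedge\alpha_2$.
\end{theorem}

Let $\Pi$ be the Banach representation dual to the localization of $M/(x,y)$ at $f$. A class in $V$ defines a $U$-map $W^*\to\Pi$. Let $\mu\in W^*$ be the coefficient of $\mathsf y^{k-2}$, and put $\mu'=\mathsf x^{k-2}\in W$. These are highest weight vectors.

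\subsection{Relation with classical $q$-expansions}

The Hodge--Tate map of the universal elliptic curve, followed by that of $Y_U$, gives a map $\HT$ from cohomology to forms of weight $k$. It is the graded piece of the de Rham comparison isomorphism \cite{Fa}.

\begin{lemma}\label{lem:HT}
Let $v\in V$, and suppose $v(\mu)=j(z)$ with $z\in T^{-1}\tilde D^+(\BV(\Pi))$. Then $\theta(tP(z))=\pm a_1(\HT(v))$. The same holds for $V'$, $\mu'$ and $P'$.
\end{lemma}

\begin{proof}
We may scale $v$ to be integral. On the disc $\mathcal D_r$, the form $\mu$ is invariant under monodromy, and it induces the Hodge--Tate map $W\to\omega^{k-2}$ in the basis $\omega_{\mathrm{can}}^{k-2}$. Since $v$ is cuspidal, it yields a class $v_0\in H^1(\mathcal D_r,\CO)$, and $\HT(v)=\HT(v_0)\omega_{\mathrm{can}}^{k-2}$.

By almost purity, $v_0(g)=(g-1)\mathsf z$ for $g\in\pi_1(\tilde{\mathcal D}_r)$, where $\mathsf z$ lies in $[r]^{-1/p}\Ainf$ of the universal cover. Then $y=(\varphi-1)\mathsf z$ represents $v(\mu)$. Let $\gamma$ be the generator of the group of $\tilde{\mathcal D}_r\to\mathcal D_r$ with $\gamma[q]^a=[\epsilon^{Na}][q]^a$. Lift it to the universal cover, and put
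$$b=(\gamma-1)\mathsf z-v_0(\gamma)=\sum b_a[q]^a .$$
The cocycle $\gamma\mapsto-\theta(b)$ represents the image of $v_0$ in the cohomology of the completed structure sheaf. The cocycle $\gamma\mapsto1$ corresponds to $d\log q^{1/N}$. Hence $a_1(\HT(v))=\pm\theta(b_1)/N$.

The identity $(\varphi-1)b=(\gamma-1)y$ reads $\varphi(b_{a/p})-b_a=([\epsilon^{Na}]-1)y_a$. Take $a=p^{-i}$, apply $\varphi^i$ and sum over $i\ge0$. This gives
$$-b_1=([\epsilon^N]-1)\sum_{i\ge0}\varphi^i(y_{p^{-i}}).$$
The other terms $\varphi^{-i}(y_{p^i})$ in the definition of $P$ lie in $[r]^{-2}\Ainf\otimes\CO$. So $P(z)+b_1/([\epsilon^N]-1)$ lies in $[r]^{-2}\Ainf\otimes\CO$. Multiply by $t$ and apply $\theta$.
\end{proof}

\subsection{A computation with $\mathfrak{sl}_2$}

Let $\mathbf L$ be the free $E[[a,b]][[t]]$-module on $e_1,e_2$. Let $\lie$ act by $u^+=t$, $[h,t]=2t$ and
$$he_1=(1-s-a)e_1,\qquad he_2=(1+s+a)e_2+bt^se_1,$$
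$$4u^+u^-=(s+a)^2-(h-1)^2 .$$
Put $L=\mathbf L/(a,b)$. The deformation $\mathbf L$ gives classes $\xi_a,\xi_b\in\Ext^1_\lie(L,L)$, which anticommute and have square zero.

We identify $W$ with $L/(t^se_1,e_2)$ by $\mathsf y^{k-2}\mapsto e_1$, and write $\mathrm{pr}:L\to W$ for the projection. Thus
\begin{equation}\label{eq:fact}
t^{s-1}e_1=(k-2)!\,\mu'\quad\text{in }W.
\end{equation}
There is a $\lie$-map $\nu:W\to L[1/t]/L$ with $\nu(t^{s-1}e_1)=t^{-1}e_2$. Let $\delta\nu\in\Ext^1_\lie(W,L)$ be its coboundary.

\begin{lemma}\label{lem:sl2}
The trace of $\mathrm{pr}\circ\xi_a\circ\xi_b\circ\delta\nu\in\Ext^3_\lie(W,W)$ takes the value $\pm s/2$ on $h\wedge u^+\wedge u^-$.
\end{lemma}

\begin{proof}
Let $0\to Z_1\to Z_0\to W\to0$ be the resolution by Verma modules, with generators $m_0\mapsto t^{s-1}e_1$ and $m_1=(u^-)^sm_0$. Let $\partial\in\Ext^1(W,Z_1)$ be its class. It is represented by a cocycle which vanishes on $h$ and $u^+$. Its value on $u^-$ sends $(u^-)^{s-1}m_0$ to $m_1$ and kills the other weight vectors.

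When $a=0$ we compute
\begin{align*}
u^-t^ie_1&=i(s-i)t^{i-1}e_1,\\
u^-t^ie_2&=-i(s+i)t^{i-1}e_2-\tfrac b2(s+2i)t^{s+i-1}e_1 .
\end{align*}
In $\mathbf L[1/t]/\mathbf L$ modulo $a$, the vector $t^{-1}e_2$ is a highest weight vector, and
$$(u^-)^st^{-1}e_2=\tfrac{bs}2\,(s-1)!^2\,t^{-1}e_1 .$$
Hence $\xi_b\circ\nu=\pm\frac s2(s-1)!^2\,\nu_1\circ\partial$, where $\nu_1:Z_1\to L[1/t]/L$ sends $m_1$ to $t^{-1}e_1$.

By Shapiro's lemma, $\Ext(Z_1,-)$ is computed by cochains on the Borel subalgebra. Since $(h+s+1)t^{-1}e_1=-at^{-1}e_1$, the class $\xi_a\circ\nu_1$ is the cocycle $h\mapsto\mp t^{-1}e_1$, $u^+\mapsto0$. Its coboundary in $\Ext^2(Z_1,L)$ is $h\wedge u^+\mapsto\pm e_1$.

Now compose this with $\mathrm{pr}$ and $\partial$, and evaluate on $h\wedge u^+\wedge u^-$. The resulting endomorphism of $W$ sends $(u^-)^{s-1}t^{s-1}e_1=(s-1)!^2e_1$ to $\pm e_1$ and kills the other weight vectors. Its trace is $\pm(s-1)!^{-2}$. Since connecting maps commute up to sign, the lemma follows.
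\end{proof}

\subsection{Proof of Theorem \ref{thm:rec}}

\emph{Step 1: the vectors.} By Proposition~\ref{prop:w}(1) we can write $\Pi=V\otimes\Pi_0$ with $\BV(\Pi_0)=V^*$, in such a way that $P$ is the evaluation map on $V\otimes V^*$. Put $N=\Pi_0^\vee$. Then $\BV(\check\Pi_0)=V(1)$.

The maps \eqref{eq:kappa} give in the limit a map $\kappa$ from $V^*(-1)\otimes\check\Pi_0$ to the $f$-eigenspace in compactly supported completed cohomology. Its kernel and cokernel are small. By the definition of $w$, the composite $P'\circ\BV(\kappa)$ is $w(f)$ times the evaluation map on $V^*(-1)\otimes V(1)$.

The embedding of $V$ in $\Hom_U(W^*,\Pi)$ is $y\mapsto y\otimes v$ for some $v:W^*\to\Pi_0$. Similarly $V'=\kappa(V^*(-1)\otimes v')$ for some $v':W\to\check\Pi_0$. Here we use that $H^1(U,-)$ and $H^2(U,-)$ vanish on finite-dimensional representations, and that $\bar f^S$ has no component in a small representation.

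Since $f^S$ and $\bar f^S$ have no coefficients of index divisible by $p$, the operator
$$\omega=\sum_{i=0}^{p-1}n(i/p)=T/\varphi^{-1}(T)$$
kills $v(\mu)$, and we can choose $v'$ so that it kills $v'(\mu')$. On the kernel of $\omega$ the operator $\varphi^{-1}(T)$ is invertible. So by (C3),
$$v(\mu)=j(z),\qquad v'(\mu')=j(z'),\qquad z,z'\in\omega^{-1}\varphi^{-1}(T)\tilde D^+ .$$

Complete $\omega_f$ to a basis $\omega_f,\eta$ of $D_{\mathrm{dR}}(V(1))$, and put $e_1=\omega_f$ and $e_2=t^s\eta$. Their $E[[t]]$-span $L$ satisfies $D^+_{\mathrm{dif},i}(V(1))=\QQ_p(\mu_{p^i})\otimes L$ for large $i$. By Lemma~\ref{lem:HT}, the linear form $\theta(tz)$ takes the values $\pm1$ on $e_1$ and $0$ on $e_2$. By the same lemma we can scale $\eta$ so that $\theta(tz')=e_2$, and then
\begin{equation}\label{eq:fbar}
\omega_{\bar f}=\pm w(f)^{-1}\kappa(\eta^*\otimes v'),
\end{equation}
where $\eta^*(\omega_f)=0$ and $\eta^*(\eta)=1$.

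\emph{Step 2: the Poincar\'e pairing.} Since $x,y$ is regular on $M$, a tangent vector $\xi$ at $f$ gives a self-extension $N_\xi$ of $N$. Its $(\varphi,\Gamma)$-module is that of $V_\xi(1)$, where $V_\xi$ is the corresponding deformation of $V$. Let $\xi_x,\xi_y\in\Ext^1_U(N,N)$ be the classes for $\xi=\partial_x,\partial_y$. Let $\delta v'\in\Ext^1_U(W,N)$ be the coboundary of $v'$, and $v^*:N\to W$ the transpose of $v$. Define
$$\mathcal J=\tr(v^*\circ\xi_x\circ\xi_y\circ\delta v')\in H^3(U,E)=E.$$
The connecting maps in \eqref{eq:kappa} already exist on $U$-cohomology with coefficients twisted by $W^*$. Followed by \eqref{eq:top}, they carry $y'\otimes v'$ to the classical class $\kappa(y'\otimes v')$. Followed instead by reduction modulo $(x,y)$, the last two of them give $\pm\xi_x\xi_y$. Therefore
$$(y\otimes v,\kappa(y'\otimes v'))=\pm\langle y,y'\rangle\mathcal J .$$
Let $\mathsf X'$ be the endomorphism sending $\eta$ to $\omega_f$ and killing $\omega_f$. By \eqref{eq:fbar},
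\begin{equation}\label{eq:X}
\mathsf X=\pm w(f)^{-1}\mathcal J\,\mathsf X'.
\end{equation}

\emph{Step 3: passage to the Lie algebra.} Extension of scalars to the distribution algebra of $U$ is an exact functor $N\mapsto N^{\mathrm{an}}$ \cite{ST}. It carries $\mathcal J$ to the corresponding class in $H^3(\lie,E)$. Lazard's isomorphism identifies the integral cohomology of a uniform group with that of its Lie lattice \cite{HKN}. So $\mathcal J$ is, up to a unit, the value of this class on $p^{3n}h\wedge u^+\wedge u^-$.

For $l\in N^{\mathrm{an}}$, let $\iota(l)\in L$ be the normalized trace of $\varphi^{-i}(l^{(i)})\in\QQ_p(\mu_{p^i})\otimes L$. This is independent of $i$ for large $i$, because $\psi(l^{(i+1)})=l^{(i)}$, where $\psi$ is here the left inverse of $\varphi$. In the same way we define $\iota:N_\xi^{\mathrm{an}}\to L_\xi$. By Kato's formula for the dual exponential \cite{Ka93}, $L_\xi$ is $L$ over the dual numbers, with $\nabla$ perturbed by $\exp^*\xi$.

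The map $\iota$ carries $u^+$ to $t$, and $h$ to $2\nabla+1-s$. The Casimir element $4u^+u^-+(h-1)^2$ acts on $D_{\mathrm{rig}}(V_\xi(1))$ as an endomorphism of $(\varphi,\Gamma)$-modules. Modulo $t$ it equals $(h-1)^2$, which is a scalar by the Cayley--Hamilton identity. An endomorphism is determined by its action on the Sen module, so the Casimir element is this scalar (compare \cite{Do}).

Write $\exp^*\xi=\alpha_1(\xi)\mathsf H+\alpha_2'(\xi)\mathsf X'$, with $\mathsf H$ diagonal in the basis $\omega_f,\eta$. We have shown that $\iota$ is a $\lie$-map to the specialization of $\mathbf L$ at
\begin{equation}\label{eq:ab}
a=\pm2\alpha_1(\xi),\qquad b=\pm2\alpha_2'(\xi).
\end{equation}

We claim that
\begin{equation}\label{eq:two}
\iota\circ\delta v'=(k-2)!\,\delta\nu,\qquad v^*=\pm(1-p^{-1})\,\mathrm{pr}\circ\iota .
\end{equation}
For the first formula, note that $u^+$ is nilpotent on $W$ and invertible on $L[1/t]$. So $\iota$ extends uniquely to a $\lie$-map from the extension $\delta v'$ to $L[1/t]$. The element $z'$ lifts $\mu'$, and $\varphi^n(T)z'$ lies in $\beta(N)$. Applying $\iota$ to the latter shows that $t\iota(z')\equiv\theta(tz')=e_2$ modulo $t$. Now use \eqref{eq:fact}.

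For the second formula it suffices to evaluate both sides on $\mu$, using (C3). We have
$$z^{(i)}=\varphi^{i-1}(T)\,z_i/\varphi^i(\omega),$$
where the $z_i$, like the $l^{(i)}$, are bounded on a fixed annulus. The residue in (C3) is the sum of the residues at the zeros of $\varphi^i(\omega)$ and of the residue along the inner circle. The last tends to $0$, because $\varphi^{i-1}(T)\to0$ and $\varphi^i(\omega)\to p$ there. The zeros are the $(p-1)p^{i-1}$ conjugates of $\zeta_{p^i}-1$, and $\varphi^{-i}$ carries $dT/(1+T)$ to $p^{-i}dt$. In the limit we get $\pm(1-p^{-1})$ times the value of $\theta(tz)$ on $\iota(l)$. This proves \eqref{eq:two}.

\emph{Step 4: conclusion.} By \eqref{eq:ab}, \eqref{eq:two} and Lemma~\ref{lem:sl2},
$$\mathcal J\sim p^{3n}\cdot p^{-1}\cdot(k-2)!\cdot\frac s2\cdot4\,(\alpha_1\wedge\alpha'_2)(\partial_x,\partial_y).$$
In particular $\mathcal J\ne0$. By \eqref{eq:X}, $\alpha_2'=\pm w(f)^{-1}\mathcal J\alpha_2$. Substituting and cancelling $\mathcal J$ gives the theorem. \qed

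\section{The determinant of Galois cohomology}\label{sec:det}

\subsection{The fundamental line in families}

On $\gX$, let $\CB=\mathfrak{pgl}_2(1)$ with the adjoint action. The trace form identifies it with $\mathfrak{sl}_2^*(1)$, and rationally with $\ad^0(1)$. The complex $\CK=R\Gamma_c(\ZZ[1/S],\CB)$ is obtained by tensoring $\CB$ with a perfect complex over the completed group ring \cite[\S1.6]{FK}. So it is perfect, compatible with base change, and $\PGL_2$-equivariant. Put $\Delta=\det\CK$.

\begin{lemma}\label{lem:s}
Some positive power $\Delta^{\otimes n_0}$ has an invariant nowhere vanishing section $\mathbf s$.
\end{lemma}

\begin{proof}
The stabilizer of $\bar\rho$ is $1$, $\mathbb G_m$ or $\PGL_2$. It acts trivially on the fibre of $\Delta$. In the case of $\mathbb G_m$, this is because $R\Gamma_c$ of each weight space of $\CB$ has Euler characteristic zero. So $\Delta$ has a nonzero invariant section on the closed orbit of $\bar\rho$. By geometric reductivity \cite{Se}, a power of it extends to an invariant section on $\gX$. Its zero locus is closed and stable and omits $\bar\rho$, so it is empty.
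\end{proof}

For any matrix $Z$ we have $Z+cZc=\tr(Z)+\tr(Zc)c$. Hence, over any $\CO$-flat base, $\CB^+$ is the kernel of the surjective form $Z\mapsto\tr(Zc)$ on $\mathfrak{pgl}_2$. So $\det\CB^+$ is free, with basis
$$\mathbf e=e_{12}\wedge e_{21},$$
where $e_{12},e_{21}$ are the elementary matrices in a basis of eigenvectors of $c$ after inverting $p$.

At cuspidal points, and hence at the generic points of $\Spec\TT$, the cohomology of $\CK$ consists of $\CB^+$ in degree $1$ and the cotangent space in degree $2$. So we can define a rational section of $\Delta$ above $\Spec\TT$, and an invariant rational function, by
$$\mathbf z=2w\,\mathbf e^{-1}\otimes dx\wedge dy,\qquad u=\mathbf z^{n_0}/\mathbf s\in\Frac\TT .$$
If $x,y$ are adapted to $f$, then $u$ is regular at $f$. The value $u(f)$ is a unit if and only if $\mathbf z(f)$ is a basis of the integral lattice in $\det R\Gamma_c(\ZZ[1/S],B)$.

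\subsection{Primes of height one}

\begin{prop}\label{prop:u}
Let $\gq$ be a prime of $\TT$ of height one. Then $u\in\TT_\gq$. It is a unit there if $\gq$ is Eisenstein, or if $R_\gq=\TT_\gq$ is a complete intersection.
\end{prop}

\begin{proof}
Suppose that $\gq$ is Eisenstein. Over the ring in Proposition~\ref{prop:w}(3), the cohomology of $\CK$ consists of $\CB^+$ and the free module of differentials, and $2$ is invertible. So the claim follows from Proposition~\ref{prop:w}(4).

Suppose that $\gq$ is not Eisenstein. Complete $\gX\times_R\Spec\TT$ at a closed point, above $\gm$, in the closure of the fibre over $\gq$. Localize at a prime minimal among those lying over $\gq$. We get a reduced local ring $\mathsf T$ of dimension one, faithfully flat over $\TT_\gq$. We compute $\CK$ over $\mathsf T$.

The groups $H^0(G_\ell,\CB)$ vanish generically, hence vanish. So $H^1(\CK)/\CB^+$ consists of locally trivial classes in $H^1(G_S,\CB)$. It vanishes generically, so it is killed by a non-zero-divisor $b$. But $H^1(G_S,\CB)[b]=H^0(G_S,\CB/b)$ injects into $H^0(G_p,\CB/b)=H^1(G_p,\CB)[b]$. Therefore $H^1(\CK)=\CB^+$.

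By Poitou--Tate duality \cite[Ch.\ 5]{Ne}, $\tau_{\ge2}\CK$ is dual to the truncation $\tau_{\le1}$ of the cohomology of $G_S$ with coefficients in $\mathfrak{sl}_2$. Cocycles are derivations of the framed deformation ring. Hence
$$\tau_{\ge2}\CK\simeq[\,\Omega_{\gX/\CO}\otimes\mathsf T\to\mathfrak{sl}_2^*\otimes\mathsf T\,]$$
in degrees $2$ and $3$. Since $\gX$ is a $\PGL_2$-torsor here, $\Omega_{\gX/\CO}\otimes\mathsf T$ is the sum of $\Omega_{R/\CO}\otimes\mathsf T$ and $\mathfrak{pgl}_2^*\otimes\mathsf T$. So $\Omega_{R/\CO}\otimes\mathsf T$ has finite projective dimension, necessarily at most one. As $\det\mathfrak{sl}_2=2\det\mathfrak{pgl}_2$, we obtain
$$\Delta\otimes\mathsf T=2\,\mathbf e^{-1}\otimes\det(\Omega_{R/\CO}\otimes\mathsf T).$$
The torsion module $\Omega_{R/\Lambda}\otimes\TT_\gq$ has projective dimension at most one, so its Fitting ideal is generated by a non-zero-divisor $\mathfrak d$. Then $2\mathfrak d^{-1}\mathbf e^{-1}\otimes dx\wedge dy$ generates $\Delta\otimes\mathsf T$. Thus $u$ is $(w\mathfrak d)^{n_0}$ times a unit of $\TT_\gq$.

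It remains to study $w\mathfrak d$. Choose $g\in G_S$ with $\tr g\notin\gq$. Since $\Phi$ takes values in $\Lambda$, we have $w\tr g\in\mathfrak C$. Let $\mathfrak i$ be the kernel of multiplication $\TT\otimes_\Lambda\TT\to\TT$. We have $\Omega_{\TT/\Lambda}=\mathfrak i/\mathfrak i^2$, and $\Fitt(\mathfrak i)$ kills $\mathfrak i$. So any $z\in\Fitt(\Omega_{\TT/\Lambda})$ lifts to an element of $\TT\otimes_\Lambda\TT$ killed by $\mathfrak i$. Applying the form $\Tr(w\tr g\,\cdot)$ to the first factor of this lift gives $zw\tr g$, which therefore lies in $\TT$. Since $\Omega_{R/\Lambda}$ surjects onto $\Omega_{\TT/\Lambda}$, it follows that $w\mathfrak d\in\TT_\gq$.

If $R_\gq=\TT_\gq$ is a complete intersection, then $\mathfrak C_\gq=\mathfrak d^{-1}\TT_\gq$ by Tate's formula for the different. So $w\mathfrak d$ is a unit by Proposition~\ref{prop:w}(4).
\end{proof}

The normalization of an irreducible component of $\Spec\TT$ is the spectrum of a normal local domain. By the proposition, $u$ belongs to this domain.

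\subsection{Congruent forms}

Let $f_1,f_2$ be cuspidal lifts of $\bar\rho$, unramified outside $S$, with determinants $\psi_1,\psi_2$. When $p=2$ these cannot always be made equal by twisting, so we glue the two Hecke algebras $\TT_1,\TT_2$. We use the same exponent $m$ for both.

Put $\CO'=\CO\times_\FF\CO$. Let $R'$ be the pseudodeformation ring over $\CO'$ with determinant $(\psi_1,\psi_2)$, and $\TT'$ its image in $\TT_1\times\TT_2$. As before we can choose parameters $x,y\in R'$ adapted to $f_1$ on the first factor and to $f_2$ on the second.

\begin{prop}\label{prop:cong}
With these choices, $\mathbf z(f_1)$ is a basis of the integral lattice if and only if $\mathbf z(f_2)$ is.
\end{prop}

\begin{proof}
The module $\BM/\varpi$ and the reduction of $\Phi$ are constructed from $\sigma/\varpi$ alone, which is the same for $\psi_1$ and $\psi_2$. So $\TT_1$ and $\TT_2$ have the same reduced special fibre. With Proposition~\ref{prop:w}(2), this shows that $\Spec\TT'$ is connected in codimension one. Moreover $(\Phi_1,\Phi_2)$ maps $R'[G_S]$ to $\CO'[[x,y]]$.

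Lemma~\ref{lem:s} and the proof that $u\in\TT_\gq$ now apply verbatim over $\CO'$. We get $u\in\Frac\TT'$ lying in $\TT'_\gq$ for every $\gq$ of height one. Let $Y$ be a component containing $\gq$. Since the normalization of $Y$ is local, $u$ is a unit on it if and only if the image of $u$ in the residue field of $\gq$ is a unit of the normalization of $\TT'/\gq$. This condition does not involve $Y$. By connectedness, $u$ is a unit on the normalizations of all the components or of none. On a component through $f_i$, it is a unit if and only if $u(f_i)$ is.
\end{proof}

\section{The Taylor--Wiles construction}\label{sec:tw}

In this section we assume that \emph{$\bar\rho(I_\ell)$ is not scalar for any $\ell\in S-\{p\}$}.

\begin{theorem}\label{thm:tw}
For every non-Eisenstein prime $\gq$ of $\TT$ of height one, $R_\gq=\TT_\gq$ is a complete intersection. Consequently $u$ is a unit on the normalization of $\TT$.
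\end{theorem}

The second assertion follows from the first and Proposition~\ref{prop:u}.

\subsection{Local deformation rings and types}

Let $\rho_0:G_S\to\GL_2(\FF)$ have semisimplification $\bar\rho$. For $\ell\in S-\{p\}$, let $R_\ell$ classify the lifts of $\rho_0|_{G_\ell}$ with determinant $\psi$ on $I_\ell$. The \emph{type} of a lift in characteristic zero is the restriction of its trace to $I_\ell$.

\begin{lemma}\label{lem:types}
\begin{enumerate}
\item $R_\ell$ is formally smooth of relative dimension $4$ over a finite flat reduced complete intersection $\CO$-algebra, whose geometric points in characteristic zero are the types.
\item For each collection $\tau=(\tau_\ell)$ of types there is a lattice $\sigma_\tau$ of determinant $\psi$, such that the cuspidal points of $\TT(\sigma_\tau)$ are those of $\TT$ of type $\tau$. The support of $\BM(\sigma_\tau)/\varpi$ does not depend on $\tau$.
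\end{enumerate}
\end{lemma}

\begin{proof}
We take for $\sigma_\tau$ a lattice in the product of the usual $\GL_2(\ZZ_\ell)$-types \cite{He}, using the Steinberg representation of $\GL_2(\FF_\ell)$ when $\tau_\ell$ is scalar. The first part of (2) is then the defining property of types. Let $I'$ be the kernel of the maximal pro-$p$ quotient of $I_\ell$. The restriction of a lift to $I'$ is determined up to conjugacy. There are three cases.

Suppose $\rho_0|_{I'}$ is irreducible. Then $p$ is odd, the lifts are twists of one of them, and there is a single type.

Suppose $\rho_0|_{I'}$ is a sum of two distinct characters. Then the lifts correspond to the lifts of a character of $F_\ell^\times$, for a quadratic \'etale $\QQ_\ell$-algebra $F_\ell$. The base in (1) is the group algebra of the $p$-part of $\CO_{F_\ell}^\times/\ZZ_\ell^\times$. The Brauer character of the $\GL_2(\ZZ_\ell)$-type attached to a character of $F_\ell^\times$ depends only on the reduction of that character.

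Suppose $\rho_0|_{I'}$ is scalar. After a twist, a lift is a pair of matrices with $\phi\Sigma\phi^{-1}=\Sigma^\ell$, where $\Sigma$ has nontrivial unipotent reduction. Such a $\Sigma$ is cyclic. So the lifting functor is smooth over that of the characteristic polynomials for which $\Sigma$ and $\Sigma^\ell$ have the same trace. This is a monic equation of degree $\ell$ in $\tr\Sigma$, with distinct roots, which proves (1). The $\GL_2(\FF_\ell)$-types are Steinberg, principal series or cuspidal, with Brauer characters $\mathrm{St}$, $\mathrm{St}+1$ and $\mathrm{St}-1$. The trivial representation contributes nothing to $\BM$, because $\bar\rho(I_\ell)$ is not scalar.

In each case the last claim of (2) follows from the exactness of $\BM$.
\end{proof}

By Theorem~\ref{thm:dual}, $\Spec\TT(\sigma_\tau)$ is the union of the components of $\Spec\TT$ of type $\tau$.

Let $R_p$ and $R_\RR$ classify the lifts of $\rho_0$ with determinant $\psi$ on $G_p$ and on $\langle c\rangle$. By \cite{BIP}, $R_p$ is a normal complete intersection, flat over $\CO$ of relative dimension $6$. The ring $R_\RR$ is a completion of the quadric $\{\tr=0,\ \det=-1\}$, which is flat over $\CO$ with geometrically normal fibres.

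Let $R^{\mathrm{loc}}$ be the completed tensor product of $R_p$, $R_\RR$ and the $R_\ell$, and put $\nu=\#S$. Then $R^{\mathrm{loc}}$ is a reduced $\CO$-flat complete intersection of relative dimension $4\nu+4$. Its irreducible components are normal, and correspond to the collections $\tau$.

\subsection{Galois cohomology}

Let $\gq$ be as in the theorem. Suppose first that the representation at $\gq$ is induced from a quadratic field. Since $\TT/\gq$ has dimension $2$, the field is imaginary, and $V(\gq)$ is the image of a whole component of the space of its characters with prescribed transfer. Such a component contains algebraic characters with distinct Hodge--Tate weights. So $V(\gq)$ contains a cuspidal point. There $R$ is regular and has the same dimension as $\TT$. This proves the theorem for such $\gq$.

Otherwise, the loci in $V(\gq)$ where the representation is reducible, induced, or of projective image $A_4$, $S_4$ or $A_5$ lie in a proper closed subset. Choose a prime $\gp\supset\gq$ of dimension one outside it. After enlarging $\CO$, it gives a representation
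$$\rho:G_S\to\GL_2(\CO_L),$$
where $L$ is a local field, of either characteristic, with residue field $\FF$. The Zariski closure of its image contains $\SL_2$. We take $\rho_0$ to be its reduction. We will show that $R_\gp=\TT_\gp$ is a complete intersection.

We say that $\tau$ \emph{passes through $\gp$} if $\rho$ lies on the corresponding component of $R^{\mathrm{loc}}$. In that case $\gp\in\Spec\TT(\sigma_\tau)$. This is clear if $L$ has characteristic zero, and follows from Lemma~\ref{lem:types}(2) otherwise.

Let $G'\subset G_S$ be the subgroup fixing $\QQ(\mu_{p^\infty},p^{1/p^\infty})$.

\begin{lemma}\label{lem:phi}
There are $\phi_1,\dots,\phi_r\in G'$, with $\rho(\phi_i)$ regular semisimple, such that the classes in $H^1(G_S,\ad\rho(1)\otimes L)$ vanishing on every $\langle\phi_i\rangle$ form a space of dimension at most $1+\dim H^0(G_S,L(1))$.
\end{lemma}

\begin{proof}
The quotient $G_S/G'$ is solvable. So the Zariski closure of the image of any open subgroup of $G'$ contains $\SL_2$, and regular semisimple elements are dense in $G'$.

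A cocycle defines a first order deformation of $\rho|_{G'}$. If its class vanishes on every regular semisimple element, this deformation has constant trace. It is then trivial, because $\rho|_{G'}$ is absolutely irreducible. So the class comes from
$$H^1(G_S/G',L(1))\subset H^1(G_{\{p\}},L(1))=\ZZ[1/p]^\times\otimes L,$$
and the last space has dimension $1+\dim H^0(G_S,L(1))$. Finitely many $\phi_i$ suffice, since the cohomology is finite-dimensional.
\end{proof}

For each $n\ge1$ choose a set $Q_n=\{q_1,\dots,q_r\}$ of primes whose Frobenius elements tend to the $\phi_i$ as $n\to\infty$. We require that $-1$ and $p$ are $p^n$-th powers modulo $q_i$, and that $q_i\equiv1\bmod p^n$. Put $Q_0=\emptyset$.

Let $\Gamma_n$ be the largest quotient of $G_{S\cup Q_n}$ in which the image of $\ker\bar\rho$ is pro-$p$. These groups have boundedly many generators, so they are quotients of one finitely generated free profinite group $\mathcal F$, compatibly with their maps to $\Gamma_0$. By a diagonal argument we pass to a subsequence along which the kernels stabilize in every finite quotient of $\mathcal F$. Let $\Gamma_\infty$ be the limit quotient.

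We also arrange that the maps from the decomposition groups at $S\cup\{\infty\}$ converge. Likewise we arrange that Frobenius elements and generators of inertia at $q_i$ converge, to elements $\phi_i$ and $\iota_i$ of $\Gamma_\infty$. Then $\phi_i$ commutes with $\iota_i$, and the $\iota_i$ normally generate the kernel of $\Gamma_\infty\to\Gamma_0$.

Let $R_\infty$ be the pseudodeformation ring of $\Gamma_\infty$ with determinant $\psi$ on $G_p$, on $\langle c\rangle$ and on the $I_\ell$ for $\ell\in S$. Let $R_\infty^\square$ classify the corresponding deformations of $\rho_0$ with a framing at each place of $S\cup\{\infty\}$. It is an $R^{\mathrm{loc}}$-algebra. Let $\hat R$ be its completed local ring at the prime given by $\rho$. Then $\hat R$ is faithfully flat over $(R_\infty)_\gp$, of relative dimension $4\nu+3$, with regular fibres.

\begin{lemma}\label{lem:pres}
$\hat R$ is a quotient of a reduced complete intersection $\hat A$ of dimension $4\nu+2r+5$, whose irreducible components correspond to the $\tau$ passing through $\gp$.
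\end{lemma}

\begin{proof}
Let $\ad_a$ be $\ad\rho$ modulo the $a$-th power of a uniformizer of $L$. Consider the derivations of $R^\square_\infty$ over $R^{\mathrm{loc}}$ with values in $\CO_L$ modulo that power. For large $n$ they are the cocycles of $G_{S\cup Q_n}$ in $\ad_a$, with trivializations at $S\cup\{\infty\}$, modulo coboundaries. By the Greenberg--Wiles formula they have length
$$h^1_{Q_n}-h^0(G_S,\ad_a(1))+\sum_{q\in Q_n}h^0(G_q,\ad_a(1)),$$
where $h^1_{Q_n}$ is the length of the group of classes in $H^1(G_S,\ad_a(1))$ trivial at $Q_n$. Up to an error independent of $a$, the last sum is $2ra$. By Lemma~\ref{lem:phi}, the first two terms contribute at most $a$, up to such an error. So the relative differentials have dimension at most $2r+1$ at $\rho$.

Choose a map $R^{\mathrm{loc}}[[x_1,\dots,x_{2r+1}]]\to R_\infty^\square$ whose relative differentials vanish at $\rho$. The prime of the source below $\rho$ cannot be maximal, since the continuous differentials of a local field of characteristic $p$ are nonzero. So it has dimension one, and the map of completed local rings is finite and unramified. Thus $\hat R$ is a quotient of a finite \'etale local extension $\hat A$ of the completed local ring of the source. Each component of $R^{\mathrm{loc}}$ is normal and excellent, so its preimage in $\Spec\hat A$ is normal. Being local, this preimage is empty or irreducible.
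\end{proof}

\subsection{The construction}

Fix $\tau$ passing through $\gp$. Let $\Delta_n\cong(\ZZ/p^n)^{2r}$ be the quotient of the product of the Iwahori subgroups at $Q_n$ given by the diagonal entries modulo $p^n$-th powers. The scalars $-1$ and $p$ are trivial in $\Delta_n$. So we can form
$$\BM_n=\BM(\sigma_\tau\otimes\CO[\Delta_n]).$$

Let $R_{\mathcal F}$ be the pseudodeformation ring of $\mathcal F$. Put $\mathcal P=R_{\mathcal F}[[d_1,\dots,d_{2r}]]$ and $\ga=(d_1,\dots,d_{2r})$. The ring $\mathcal P$ acts on $\BM_n$, with the $1+d_i$ acting as generators of $\Delta_n$. Let $J\supset\ga$ be the kernel of $\mathcal P\to\TT(\sigma_\tau)$. Put
$$\delta_n=\prod_{q\in Q_n}\bigl(q\tr(\mathrm{Frob}_q)^2-(1+q)^2\det(\mathrm{Frob}_q)\bigr).$$
We may assume that the $\delta_n$ converge in $\mathcal P$. The limit $\delta$ is the product of the discriminants of the $\phi_i$, so it is nonzero at $\gp$. The modules $\BM_n$ have the following properties.

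\begin{enumerate}
\item[(a)] $\BM_n$ is flat over $\CO[\Delta_n]$, and $\BM_n/\ga=\BM((\sigma_\tau)_{Q_n})$. This holds because $\BM$ is exact.
\item[(b)] $\BM_n$ is generated over $\mathcal P$ by a number $g$ of elements independent of $n$, by Proposition~\ref{prop:fin}.
\item[(c)] There are maps $\BM(\sigma_\tau)\to\BM_n/\ga\to\BM(\sigma_\tau)$ with composite $\prod_{q\in Q_n}(q+1)$.
\item[(d)] $\delta_nJ$ kills $\BM_n/\ga$. Indeed a classical point of Iwahori level is either old at $Q_n$, or killed by $\delta_n$.
\item[(e)] The two elements $1+d_i$ belonging to $q$ are the roots of the characteristic polynomial of a generator of inertia at $q$. This too holds at classical points.
\end{enumerate}

After passing to a subsequence, the annihilators of the $\BM_n$ stabilize modulo each power of the maximal ideal $\gm_{\mathcal P}$. Let $J_\infty$ be their limit, and let $\TT^\tau_\infty$ be the image of $R_{\mathcal F}$ in $\mathcal P/J_\infty$. It is a quotient of $R_\infty$ on which the traces of the $I_\ell$ are given by $\tau$. By (e), $\mathcal P/J_\infty$ is finite over it.

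\begin{lemma}\label{lem:dim}
$(\TT^\tau_\infty)_\gp$ has dimension at least $2r+2$.
\end{lemma}

\begin{proof}
Let $\eta\subset\gp$ be a minimal prime of $\TT(\sigma_\tau)$. It suffices to show that $d_1,\dots,d_{2r}$ are analytically independent in $(\mathcal P/J_\infty)_\eta$, for then this ring has dimension at least $2r$. So let $\Psi$ be a homogeneous polynomial of degree $i$ over $\mathcal P$ with $\Psi(d)\in J_\infty$. We must show that each coefficient $z$ of $\Psi$ lies in $\eta$.

Choose parameters $x,y$ for $\TT(\sigma_\tau)$. By prime avoidance they lift to elements $x_n,y_n\in\mathcal P$ which are parameters for $\BM_n/\ga$. By (a) and Theorem~\ref{thm:dual}, $\BM_n$ is free over $\CO[\Delta_n][[x_n,y_n]]$. Put $I_n=(\varpi,x_n,y_n)$.

Fix $b$. The ideal $I_n^b+J^{i+1}$ contains a power of $\gm_{\mathcal P}$ independent of $n$. By (d), $\delta_n^{i+1}\Psi(d)$ therefore kills $\BM_n/(I_n^b+\ga^{i+1})$ for large $n$. For large $n$ this module is free over
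$$\CO[[x_n,y_n,d_1,\dots,d_{2r}]]/(I_n^b+\ga^{i+1}).$$
So $\delta_n^{i+1}z$ kills $\BM_n/(I_n^b+\ga)$. Apply (c), let $n\to\infty$, and then let $b\to\infty$. We find that $2^r\delta^{i+1}z$ kills $\BM(\sigma_\tau)$. Hence $z\in\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tw}]
By Lemma~\ref{lem:dim}, the preimage of $\Spec\TT_\infty^\tau$ in $\Spec\hat R$ has dimension at least $4\nu+2r+5$. By Lemma~\ref{lem:pres} it contains a component of $\Spec\hat A$, which must be the one of type $\tau$. This holds for every $\tau$ passing through $\gp$, and $\hat A$ is reduced. So $\hat R=\hat A$.

Let $\mathfrak r\subset\gp$ be a prime of $R$. By what we have just shown, it lies in some $\Spec\TT^\tau_\infty$. Lift it to a prime of $\mathcal P/J_\infty$. By (e) the lift contains $\ga$. By (b), (d) and the theory of Fitting ideals, $(\delta J)^g\subset J_\infty+\ga$. As $\delta\notin\mathfrak r$, the lift contains $J$. Thus $\mathfrak r\in\Spec\TT(\sigma_\tau)\subset\Spec\TT$, and $R_\gp\to\TT_\gp$ has nilpotent kernel. In particular $\dim R_\gp=2$.

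The ring $\hat R\otimes_{R_\infty}R$ is cut out of $\hat R$ by the conditions that the $\iota_i$ act trivially. Each $\iota_i$ lies in the centralizer of the regular semisimple matrix $\phi_i$, which is free of rank $2$. So these conditions amount to $2r$ equations, and they lower the dimension by $2r$. Hence $R_\gp$ is a complete intersection. It is generically reduced, because each of its components contains cuspidal points. So it is reduced, and equals $\TT_\gp$.
\end{proof}

\section{The Bloch--Kato conjecture for $A_f$ and $A_f(1)$}\label{sec:bk}

\subsection{Deligne's period}

We use the notation of \S\ref{ss:frame} and \S\ref{sec:rec}. The exponential is dual to $\exp^*$. So under $H^2_c=t_{B_f}\otimes E$, the element $\alpha_1\wedge\alpha_2$ is the basis of $\det t_{B_f}$ dual to $\mathsf H\wedge\mathsf X$ for the trace form.

\begin{prop}\label{prop:period}
If $x,y$ are adapted to $f$, then $\mathbf z(f)\sim b^S$.
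\end{prop}

\begin{proof}
Fix a complex embedding of $K$. Write $\omega_f=y^++y^-$ with $F_\infty y^\pm=\pm y^\pm$, and put $\wp=\tr(\mathsf XF_\infty)=(F_\infty\omega_f,\omega_{\bar f})$. Up to adding a multiple of $\mathsf X$ to $\mathsf H$, we have in the basis $y^\pm$
$$\mathsf H=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\mathsf X=\frac\wp2\begin{pmatrix}1&-1\\1&-1\end{pmatrix}.$$
Pairing these with $2\pi i\,e_{12}$ and $2\pi i\,e_{21}$ gives
$$c^+(B_f)(\mathbf e)=\pm4\pi^2\wp\;\alpha_1\wedge\alpha_2 .$$

The number $\wp$ is a Petersson norm. With $d\mu$ the hyperbolic measure,
$$\wp=\pm(4\pi)^{k-1}\int_{Y_U(\mathbb C)}|f^S|^2(\mathrm{Im}\,z)^k\,d\mu .$$
The form $f^S$ has the same $q$-expansion on all components, and
$$\sum_{(i,S)=1}|a_i|^2i^{1-k-z}=\zeta^S(z)L^S(A_f,z)/\zeta^S(2z).$$
By Rankin's formula, the mean value of the integrand is therefore
$$\frac{(k-1)!}{(4\pi)^k}\cdot\frac6{\pi^2}\,L^S(A_f,1)\prod_{\ell\in S}(1+\ell^{-1})^{-1}.$$
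The volume of $Y_U(\mathbb C)$ is $\pi/3$ times the index of $U^pU$ in $\PGL_2(\hat\ZZ)$. This index is
$$|2|_p^{-1}p^{3n}(1-p^{-2})\prod_{\ell\in S-\{p\}}\ell^m(1+\ell^{-1}).$$
Altogether
$$b^S(\mathbf e)=\pm2(k-1)!\,|2|_p^{-1}p^{3n}(1-p^{-1})\prod_{\ell\in S-\{p\}}\ell^m\cdot\alpha_1\wedge\alpha_2 .$$
The coefficient is a rational number independent of the embedding, and it is $4p^{3n-1}(k-1)!$ up to a $p$-adic unit. By Theorem~\ref{thm:rec}, this is also the coefficient of $\mathbf z(f)(\mathbf e)=2w\,dx\wedge dy$.
\end{proof}

\subsection{The value at $s=1$}

\begin{theorem}\label{thm:B}
For every newform $f$ of weight at least $2$ and every $\lambda$, the $\lambda$-part of the Bloch--Kato conjecture holds for $A_f(1)$.
\end{theorem}

\begin{proof}
Let $\bar\rho$ be the semisimple residual representation of $f$. Twisting $f$ by a Dirichlet character does not change $A_f$. So we may assume that $\bar\rho$ is unramified at each $\ell\ne p$ for which $\bar\rho(I_\ell)$ is scalar. Let $S_0$ consist of $p$ and the primes where $\bar\rho$ ramifies.

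The representation $\bar\rho$ comes, up to a Tate twist, from a modular form unramified outside $S_0$. If $\bar\rho$ is absolutely irreducible, this is part of the refined form of Serre's conjecture \cite{KW,Ki}. Otherwise we take an Eisenstein series of weight at least $3$. So the Hecke algebra of Whittaker level for $S_0$ and a suitable determinant is nonzero. It then has dimension $3$, and contains a cuspidal point $f_0$.

By Theorem~\ref{thm:tw} and Proposition~\ref{prop:period}, the conjecture holds for $A_{f_0}(1)$. Now choose $S$ containing $S_0$ and the primes dividing the level of $f$. By Propositions~\ref{prop:cong} and~\ref{prop:period}, the conjecture for $A_{f_0}(1)$ implies the one for $A_f(1)$.
\end{proof}

\subsection{The value at $s=0$}

Let $\CR$ be the Robba ring, $\Gamma=\mathrm{Gal}(\QQ_p(\mu_{p^\infty})/\QQ_p)$, and $\CR^+(\Gamma)$ its distribution algebra. To a de Rham $(\varphi,\Gamma)$-module $D$ over $\CR$, Nakamura \cite{Na} attaches a line $\Delta(D)$ with a basis $\varepsilon(D)$. The line is the determinant of the cohomology of $D$, tensored with the line of eigenvectors in $\det D$. He also defines a line $\Delta^{\mathrm{Iw}}(D)$ over $\CR^+(\Gamma)$, using Iwasawa cohomology, which specializes to every $\Delta(D(i))$.

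If $D=D_{\mathrm{rig}}(V)$ for a representation $V$ of $G_p$, both lines have integral structures. Let $d(V)$ be the valuation of $\varepsilon(D)$. The equality $d(V)=0$ is the conjecture $C_{EP}(V)$ of Fontaine and Perrin-Riou. We use the following results.

\begin{enumerate}
\item[(E1)] $d(V)+d(V^*(1))=0$, by the duality formula for $\varepsilon$ \cite{Na}.
\item[(E2)] If $V$ has finite image, then $d(V)=d(V(1))=0$. This is Breuning's theorem \cite{Br} that the local epsilon constant conjecture holds over a maximal order.
\item[(E3)] If $D$ is trianguline, $\Delta^{\mathrm{Iw}}(D)$ has a basis specializing to every $\varepsilon(D(i))$. It is the product of bases for the graded pieces $\CR e_\delta$, which correspond under $1-\varphi$ to $(1+T)^{\pm1}e_\delta$ \cite{Na}.
\item[(E4)] Let $N$ be Berger's differential equation attached to $D$. There is an isomorphism $\Delta^{\mathrm{Iw}}(N)\cong\Delta^{\mathrm{Iw}}(D)$ whose specializations carry $\varepsilon(N(i))$ to $\varepsilon(D(i))$. On cohomology it is given by the determinant of a map $N\to D$ which is a polynomial in $\nabla$, divided by another polynomial in $\nabla$ \cite{IN}.
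\end{enumerate}

\begin{lemma}\label{lem:ep}
For $A=A_{f,\lambda}|_{G_p}$ we have $d(A)=0$.
\end{lemma}

\begin{proof}
Since $A$ is self-dual, it suffices by (E1) to show that $d(A)=d(A(1))$. A unit of $\CR^+(\Gamma)$ has constant valuation on each component of weight space, equal to its Gauss valuation there. The point is to compare different components.

Let $\Gamma_n\subset\Gamma$ correspond to $1+p^n\ZZ_p$, with $n$ large. After extending scalars to the Robba ring $\CR(\Gamma)$, the map $1-\varphi$ identifies the Iwasawa cohomology of $D$ with
$$D^{\psi=0}=\CR(\Gamma)\otimes_{\CR(\Gamma_n)}(1+T)\varphi^n(D).$$
Call a basis of $\Delta^{\mathrm{Iw}}(D)$ \emph{balanced} if its ratio to a basis coming from an $\CR(\Gamma_n)$-basis of $(1+T)\varphi^n(D)$ has the same Gauss valuation on all components. This does not depend on the latter basis.

If $D$ is \'etale, an integral basis of $\Delta^{\mathrm{Iw}}(D)$ is balanced. Indeed, let $(e_i)$ be an overconvergent basis of the integral $(\varphi,\Gamma)$-module $D_0$. The vectors $(1+T)\varphi^n(e_i)$ form a basis of $D^{\psi=0}$. They also form a basis of $D_0^{\psi=0}$ over the integral boundary ring of $\Gamma$, and this module is generated by $(1-\varphi)D_0^{\psi=1}$ \cite[\S\S I.5, V.1]{Co}. The basis in (E3) is visibly balanced. The isomorphism in (E4) preserves balanced bases, because $\nabla\in\CR^+(\Gamma_n)$.

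Put $D=D_{\mathrm{rig}}(A)$. If $f$ is not supercuspidal at $p$, then $D$ is trianguline. Comparing the basis in (E3) with an integral one shows that $d(A(i))$ is independent of $i$. If $f$ is supercuspidal at $p$, the Weil--Deligne representation of $A$ has finite image. So $N=D_{\mathrm{rig}}(V)$ with $V$ of finite image. By (E4), $d(A(i))-d(V(i))$ is independent of $i$, and we conclude by (E2).
\end{proof}

\begin{theorem}\label{thm:A}
For every newform $f$ of weight at least $2$ and every $\lambda$, the $\lambda$-part of the Bloch--Kato conjecture holds for $A_f$.
\end{theorem}

\begin{proof}
We have $B_f=A_f^*(1)$, and $L(A_f,s)$ satisfies its functional equation. Given this, $C_{EP}(A)$ implies that the $\lambda$-parts of the conjectures for $A_f$ and $B_f$ are equivalent (\cite[\S5]{BF}, \cite[\S3.5]{FK}). So the theorem follows from Theorem~\ref{thm:B} and Lemma~\ref{lem:ep}.

Since $p=2$ is allowed, we make this equivalence explicit. Let $\mathcal A$ be the trace zero endomorphisms of a stable lattice, and put $\CB=\mathcal A^*(1)$. In the formulas of Fontaine and Perrin-Riou for these two lattices, all the arithmetic terms agree except the Tamagawa factors at $p$ and $\infty$; see the end of \cite{DFG}.

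Choose bases of $\det t_{A_f}$ and $\det t_{B_f}$ compatible with $\mathsf H\wedge\mathsf X$ and the canonical basis of $\det\mathcal A$. The two periods are then $\pm\wp$ and $\pm4\pi^2\wp$. The functional equation reads
$$L(A_f,0)=\frac{(k-1)\epsilon(A_f)}{2\pi^2}L(A_f,1).$$
So the ratio of the algebraic parts is $\pm2(k-1)\epsilon(A_f)$. The factor $2$ is the ratio of the Fitting ideals of $H^1(\RR,\mathcal A)$ and $H^1(\RR,\CB)$, which is a Herbrand quotient. The equality $d(A)=0$ says that $(k-1)\epsilon(A_f)$ is the ratio of the Tamagawa factors at $p$.
\end{proof}

\end{document}
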